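# Rational points in the Cantor set: a proof of the Broderick–Fishman–Reich conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the middle-third Cantor set contains $T^{\log 2/\log 3+o(1)}$ rationals of denominator at most $T$, as conjectured by Broderick, Fishman and Reich. More generally, a proper closed $\times b$-invariant subset of the circle of dimension $\kappa$ contains $O(T^{\max(\kappa,1/2)+\varepsilon})$ such rationals. This determines the almost sure exponent and the Hausdorff dimension spectrum in Mahler's problem on approximation by rationals lying in the Cantor set.

## 1. Introduction

In 1984 Mahler [Ma] asked how closely irrational points of the middle-third Cantor set $\mathcal C$ can be approximated by rationals in $\mathcal C$. The difficulty is that the ternary expansion of a rational says little about its reduced denominator.

Let $N_X(T)$ be the number of rational points of a set $X$ with reduced denominator at most $T$. Broderick, Fishman and Reich [BFR, §3] conjectured that
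$$N_{\mathcal C}(T)\ll_\varepsilon T^{\log 2/\log 3+\varepsilon}.\tag{1}$$
Heuristic and numerical evidence is given in [FS, RSTW]. Chow, Varjú and Yu [CVY] extended the conjecture to *missing-digit sets*. Such a set $K$ consists of the numbers in $[0,1]$ having a base $b$ expansion with all digits in a given set $\mathcal D\subsetneq\{0,\dots,b-1\}$. Its dimension is $\kappa=\log|\mathcal D|/\log b$.

### Previous results

- One has $T^\kappa\log T\ll N_K(T)\ll T^{2\kappa}$, by Rahm–Solomon–Trauthwein–Weiss [RSTW] and Schleischitz [Sc].
- Chow, Varjú and Yu [CVY] proved $N_K(T)\ll T^{2\kappa-\varrho}$ for some $\varrho>0$ when one digit is missing and $b\ge5$, and for two sets in base 4. Rationals *near* general self-similar sets have been studied at scales slightly below $T^{-2}$ [Ch, HL], following Bénard–He–Zhang [BHZ]. For $\mathcal C$ we have $2\kappa=1.26\ldots$, and to my knowledge no exponent below 1 was known.
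- Weiss [We] showed that the almost sure exponent in Mahler's problem is at most 2. For the sets treated in [CVY] it is less than 2. The value conjectured in [BFR] is 1.
- The dimension theory was known for denominators $3^n$ [LSV], for a symbolic height in place of the denominator [FS, TWW], and, by work of Daviaud [Da], for denominators with boundedly many prime factors. For unrestricted denominators, Daviaud's formula is conditional on a conjecture about multiplicative orders. That conjecture is false (see §9).

### New results

Write $\mathbb T=\mathbb R/\mathbb Z$.

**Theorem 1.** *Let $b\ge2$, and let $S\ne\mathbb T$ be a nonempty closed subset of $\mathbb T$ with $bS\subset S$. Put $\kappa=\dim_HS$. Then for every $\varepsilon>0$,*
$$N_S(T)\ll_{b,S,\varepsilon}T^{\max(\kappa,1/2)+\varepsilon}.$$

Since $\log2/\log3>1/2$, this proves (1).

For $\psi:\mathbb N\to(0,\infty)$, let $W_K(\psi)$ be the set of $x\in K$ such that $|x-p/q|\le\psi(q)$ for infinitely many reduced fractions $p/q\in K$. Put
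$$\delta_\psi=\liminf_{q\to\infty}\frac{-\log\psi(q)}{\log q}.$$
For irrational $x\in K$, let $\tau_K(x)$ be the supremum of the $\tau$ with $x\in W_K(q\mapsto q^{-\tau})$.

**Theorem 2.** *Let $K$ be a missing-digit set with $\sqrt b\le|\mathcal D|<b$, for example $K=\mathcal C$. Then:*

1. *$N_K(T)=T^{\kappa+o(1)}$.*
2. *$\dim_HW_K(\psi)=\kappa/\max(1,\delta_\psi)$ for every non-increasing $\psi$.*
3. *$\tau_K(x)=1$ for $\mathcal H^\kappa$-almost every $x\in K$, and $\dim_H\{\tau_K=\tau\}=\kappa/\tau$ for every $\tau\ge1$.*

Part 2 is the dimension conjecture studied in [Da]. Part 3 contains the conjecture of [BFR] that intrinsically very well approximable points form a null set.

For $\kappa<1/2$ we do not reach the exponent $\kappa$ predicted in [CVY]. Theorem 1 still improves on $T^{2\kappa}$ whenever $\kappa>1/4$.

### Method

A single denominator $q$ contributes at most about $q^\kappa$ points. We show that $q$ has a divisor $q^\flat$ which nearly determines $q$, and that the contribution of $q$ is at most about $(q/q^\flat)^\kappa$.

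To do this we replace membership in $S$ by a weaker property, *bias*, which partly survives addition. Adding points of $S$ with the same denominator turns $n$ of them into about $n^{1/\kappa}$ biased points (§4). A sieve shows that few denominators have many biased points (§3).

It remains to bound $\sum(q^\flat)^{-\theta}$ for $\theta>\max(\kappa,1/2)$. If the period $\ell$ of the expansion is prime, this is easy: $b^\ell-1$ has $O(\ell)$ prime factors, and all but $O(1)$ of them are $1\bmod\ell$. For general $\ell$ we reveal the rational in pieces, along a chain of divisors of $\ell$ (§§5–7).

Several ideas come from earlier work. Bounding the period by Bourgain's theorem is from [Da]. Averaging over denominators with the divisor bound appears in [CVY]. Growth under repeated convolution goes back to [LMP, Ho, Sh]. Section 5 is inspired by the fact that a biased polynomial is approximately determined by a few of its derivatives [BoV, KLP].

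## 2. Preliminaries

Fix $b$ and $S$ as in Theorem 1. By Furstenberg [Fu], $\kappa$ is also the box dimension of $S$. We have $\kappa<1$, because $S$ omits some block of digits. Fix $\theta$ with
$$\max(\kappa,1/2)<\theta<1 .$$

Write $e(x)=e^{2\pi ix}$ and $\hat\mu(k)=\int e(kx)\,d\mu(x)$, and let $\|x\|$ be the distance to the nearest integer. Put $C_q=q^{-1}\mathbb Z/\mathbb Z$, and let $\operatorname{den}x$ be the reduced denominator of $x$. The uniform measure on a finite set $A$ is $\mu_A$.

A *modulus* is a positive integer $q$ coprime to $b$, and $\operatorname{ord}(q)$ is the order of $b$ modulo $q$. A rational point is *periodic* if its denominator is a modulus. For a periodic function of an integer $j\ge0$, $\mathbb E_j$ denotes its mean over a period. The letters $r,s$ denote primes.

Throughout, $T$ is large and $\varepsilon>0$ is small. Implied constants may depend on $b,S,\theta$ and on the parameters $\varepsilon,c,P$. They are uniform in everything else. In proving a bound containing $T^\varepsilon$, it suffices to obtain $T^{O(\varepsilon)}$.

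We use two deep results.

**Theorem A** (Bourgain [Bo]; for prime $q$, Bourgain–Glibichuk–Konyagin [BGK]). *For every $\varepsilon>0$ there is $\eta>0$ such that the following holds for all large $q$. If $G\le(\mathbb Z/q\mathbb Z)^\times$, $|G|\ge q^\varepsilon$ and $\gcd(a,q)=1$, then*
$$\Big|\sum_{h\in G}e(ah/q)\Big|\le q^{-\eta}|G|.$$

Let $D\mid m$. A set $A\subset C_{2^m}$ is *uniform with branching numbers* $(R_i)_{0\le i<m/D}$ if every dyadic interval of length $2^{-iD}$ meeting $A$ contains exactly $R_i$ dyadic intervals of length $2^{-(i+1)D}$ meeting $A$. Then $|A|=\prod R_i$. Norms of finitely supported measures are taken with respect to counting measure.

**Theorem B** (Shmerkin; part of [Sh, Theorem 2.1] for the $L^2$ norm). *For all $\sigma>0$ and $D_0$ there are $D\ge D_0$ and $\eta>0$ such that the following holds for all large multiples $m$ of $D$. Let $\lambda,\nu$ be probability measures on $C_{2^m}$ with $\|\lambda*\nu\|_2\ge2^{-\eta m}\|\lambda\|_2$. Then, after translating $\lambda$ and $\nu$, there are uniform sets $A'\subset\operatorname{supp}\lambda$ and $A''\subset\operatorname{supp}\nu$, with branching numbers $R_i'$ and $R_i''$, such that:*

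- *$\|\lambda|_{A'}\|_2\ge2^{-\sigma m}\|\lambda\|_2$, and $\lambda(x)\le2\lambda(y)$ for all $x,y\in A'$;*
- *$\nu(A'')\ge2^{-\sigma m}$;*
- *for each $i$, either $R_i''=1$ or $R_i'\ge2^{(1-\sigma)D}$.*

We also need three basic properties of $S$.

**Lemma 3.**

(a) *Let $\theta'>\kappa$ and $0<\rho\le\rho'\le1$. The part of $S$ in any arc of length $\rho'$ can be covered by $O_{\theta'}((\rho'/\rho)^{\theta'})$ arcs of length $\rho$.*

(b) *There are $k_0\in\mathbb N$ and $c_0\in(0,1]$ such that every probability measure $\lambda$ on $S$ satisfies $\max_{1\le k\le k_0}|\hat\lambda(k)|\ge c_0$.*

(c) *A periodic point $x\in S$ with $\operatorname{den}x\le T$ has period $O(T^\varepsilon)$ under multiplication by $b$.*

*Proof.* (a) Multiply the arc by a power of $b$ comparable to $1/\rho'$, and use the box dimension of $S$.

(b) Otherwise Lebesgue measure would be a weak limit of measures on $S$, which forces $S=\mathbb T$.

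(c) By (b), $|\mathbb E_je(b^jkx)|\ge c_0$ for some $k\le k_0$. By Theorem A, $kx$ has period $O(T^\varepsilon)$. Multiplication by $k$ maps the orbit of $x$ onto that of $kx$ and is at most $k$-to-one. ∎

## 3. Moduli with many biased points

For periodic $x$ put
$$\beta(x)=\mathbb E_j\cos(2\pi b^jx).$$
Given $0<c\le1$, call $x$ *$c$-biased* if $\beta(x)\ge c$. Let $B_c(q)$ be the number of $c$-biased points of $C_q$.

We often use the following fact: a random variable that is at most 1 and has mean at least $c$ is at least $c/2$ with probability at least $c/2$.

**Lemma 4.** *Let $q_0\le T$ be a modulus, and let $1\le Q\le T$. Consider the pairs $(q,y)$ such that $q\le Q$ is a modulus, $y\in C_q$, and $y+C_{q_0}$ contains a $c$-biased point. There are $O(QT^\varepsilon)$ such pairs.*

*Proof.* Let $J$ be a large constant integer, and put $k=\lceil2\log T/\log J\rceil$ and $M=\lceil4k/c\rceil$. Choose $J=J(c,\varepsilon)$ so that
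$$2^M(4/c)^{2k}\ll T^\varepsilon.\tag{2}$$
For $0\le i<M$ let
$$f_i(x)=\frac1J\sum_{0\le j<J}e(b^{iJ+j}x).$$
Say that a $k$-element set $I\subset\{0,\dots,M-1\}$ *detects* $(q,y)$ if some $x\in y+C_{q_0}$ satisfies $\prod_{i\in I}|f_i(x)|\ge(c/4)^k$.

If $x$ is $c$-biased, then $M^{-1}\sum_i\operatorname{Re}f_i(b^ux)\ge c/2$ for a proportion at least $c/2$ of all $u$. For each such $u$, at least $cM/4\ge k$ indices satisfy $|f_i(b^ux)|\ge c/4$. The pairs to be counted form a union of orbits of $(q,y)\mapsto(q,by)$. Hence a proportion at least $c/2$ of them are detected by some $I$.

Fix $I$. Expanding the product gives
$$\prod_{i\in I}f_i(x)=\frac1{|\Lambda|}\sum_{n\in\Lambda}e(nx),$$
where $\Lambda$ is a set of $J^k\ge T^2$ distinct positive integers below $b^{MJ}=T^{O(1)}$. Split $\Lambda$ into its nonempty residue classes $\Lambda_a$ modulo $q_0$. If $I$ detects $(q,y)$, the triangle and Cauchy–Schwarz inequalities give
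$$(c/4)^{2k}\le\Big(\frac1{|\Lambda|}\sum_a\Big|\sum_{n\in\Lambda_a}e(ny)\Big|\Big)^2\le\frac1{|\Lambda|}\sum_a\frac1{|\Lambda_a|}\Big|\sum_{n\in\Lambda_a}e(ny)\Big|^2 .$$
By orthogonality and the divisor bound,
$$\sum_{q\le Q}\sum_{y\in C_q}\Big|\sum_{n\in\Lambda_a}e(ny)\Big|^2=\sum_{n,n'\in\Lambda_a}\ \sum_{q\le Q,\ q\mid n-n'}q\ \ll\ Q^2|\Lambda_a|+QT^\varepsilon|\Lambda_a|^2 .$$
So the number of pairs detected by $I$ is
$$\ll(4/c)^{2k}\big(Q^2q_0/|\Lambda|+QT^\varepsilon\big)\ll(4/c)^{2k}QT^\varepsilon .$$
Sum over the at most $2^M$ sets $I$ and use (2). ∎

**Proposition 5.** *Given $c$ and $\varepsilon$, one can attach to each modulus $q\le T$ a divisor $q^\flat$ such that*
$$B_c(q)\ll T^\varepsilon q/q^\flat,$$
*and such that the map $q\mapsto q^\flat$ is $O(T^\varepsilon)$-to-one.*

*Proof.* Take $\eta\le\varepsilon$ from Theorem A. Put $t=\lceil1/\eta\rceil$ and $c'=c^{2t}/2$. Choose $r_0$ so large that Theorem A applies to all primes $r\ge r_0$, and so that $r_0^{\eta/2}\ge2$ and $r_0^{\varepsilon c'}\ge2$.

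Call a prime $r\nmid b$ *good* if $r\ge r_0$ and $\operatorname{ord}(r)\ge r^\varepsilon$, and *bad* otherwise. Since $b^d-1$ has $O(d)$ prime factors, there are $O(R^{2\varepsilon})$ bad primes up to $R$. Hence
$$\prod_{r\text{ bad}}(1-r^{-3\varepsilon})^{-1}\ll1.\tag{3}$$
Write $q=q_{\rm bad}\,r_1\cdots r_m$, where $q_{\rm bad}$ is composed of bad primes and the $r_i$ are good, with repetitions allowed. Then $2^m\le T^{\varepsilon c'}$. Put $n_i=r_1\cdots r_i$ and $n_0=1$.

*Step 1: definition of $q^\flat$.* Let $A_m$ be the set of $a\in\mathbb Z/q\mathbb Z$ for which $a/q$ is $c$-biased. It contains $0$. For $i=m,\dots,1$ we define $A_{i-1}\subset A_i$ as follows.

Call a class modulo $n_{i-1}$ *rich* if at least $r_i^\varepsilon$ of its subclasses modulo $n_i$ meet $A_i$. If at least half of $A_i$ lies in rich classes, call $i$ *active* and let $A_{i-1}$ be that part of $A_i$. Otherwise let $A_{i-1}$ be the complementary part.

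The final set $A=A_0$ is invariant under multiplication by $b$, and $|A|\ge2^{-m}B_c(q)$. Each step deletes whole classes, and later steps use coarser classes. So a class modulo $n_{i-1}$ that meets $A$ has at least $r_i^\varepsilon$ subclasses meeting $A$ if $i$ is active, and fewer than $r_i^\varepsilon$ otherwise. Set
$$q^\flat=\prod_{i\text{ not active}}r_i .$$
Then $|A|\le T^\varepsilon q/q^\flat$, which gives the first assertion.

Now write $q=q_0q_1$, where $q_1$ is the largest divisor of $q$ coprime to $q_{\rm bad}q^\flat$. Then $\gcd(q_0,q_1)=1$, and every $i$ with $r_i\mid q_1$ is active. Given $q^\flat$, Rankin's trick and (3) bound the number of possible $q_0$ by
$$T^{3\varepsilon}\prod_{r\text{ bad or }r\mid q^\flat}(1-r^{-3\varepsilon})^{-1}\ll T^{4\varepsilon}.$$
It remains to show that $q_0$ nearly determines $q_1$.

*Step 2: a sum that is nearly uniform modulo $q_1$.* Choose a random $X\in A$ by selecting its classes modulo $n_1,\dots,n_m,q$ in turn, each uniformly among the subclasses meeting $A$. The law of $X$ is invariant under multiplication by $b$. Take independent copies $X_1,\dots,X_{2t}$ and put
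$$Z=X_1+\dots+X_t-X_{t+1}-\dots-X_{2t}.$$
By invariance, $\operatorname{Re}\mathbb E\,e(X/q)=\mathbb E\,\beta(X/q)\ge c$, and therefore
$$\mathbb E\,\beta(Z/q)=|\mathbb E\,e(X/q)|^{2t}\ge2c'.$$
So $Z/q$ is $c'$-biased with probability at least $c'$.

Suppose $r=r_i$ divides $q_1$. Let $\mathcal F$ be generated by the residues $X_a\bmod n_{i-1}$ for $1\le a\le2t$. Let $(X_a')$ be a conditionally independent copy of $(X_a)$ given $\mathcal F$, and let $Z'$ be the corresponding sum. The variables
$$\Delta_a=(X_a-X_a')/n_{i-1}\bmod r$$
are independent. Their laws are invariant under multiplication by $b$, and $\mathbb P(\Delta_a=0)\le r^{-\varepsilon}$ because $i$ is active. Theorem A gives, for $r\nmid\xi$,
$$|\mathbb E\,e(\xi\Delta_a/r)|\le r^{-\varepsilon}+r^{-\eta}\le r^{-\eta/2}.$$
By Fourier inversion,
$$\mathbb P(Z\equiv Z'\bmod n_i)\le r^{-1}+r^{-\eta t}\le2/r .$$
By Jensen's inequality, the Shannon entropy then satisfies $H(Z\bmod n_i\mid\mathcal F)\ge\log(r/2)$.

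Put $n_i'=\gcd(n_i,q_1)$. Since $r_i\mid q_1$, we have $n_i=\operatorname{lcm}(n_{i-1},n_i')$. Thus
$$H(Z\bmod n_i'\mid Z\bmod n_{i-1}')\ge H(Z\bmod n_i'\mid\mathcal F)=H(Z\bmod n_i\mid\mathcal F)\ge\log(r_i/2).$$
Summing over the $i$ with $r_i\mid q_1$ gives
$$H(Z\bmod q_1)\ge\log q_1-m\log2.\tag{4}$$

*Step 3: applying the sieve.* Let $U$ be the set of residues $a\bmod q_1$ arising from $c'$-biased points $a/q$. Put $p=\mathbb P(Z\bmod q_1\in U)$, so that $p\ge c'$. We have
$$H(Z\bmod q_1)\le\log2+p\log|U|+(1-p)\log q_1 .$$
Together with (4), this gives $|U|\ge2^{-(m+1)/c'}q_1\gg T^{-\varepsilon}q_1$.

Residues modulo $q_1$ correspond to cosets of $C_{q_0}$ in $C_q=C_{q_0}\oplus C_{q_1}$. So there are $\gg T^{-\varepsilon}q_1$ points $y\in C_{q_1}$ for which $y+C_{q_0}$ contains a $c'$-biased point. By Lemma 4, for fixed $q_0$ this holds for only $O(T^{2\varepsilon})$ values of $q_1$ in each dyadic range. Hence $q\mapsto q^\flat$ is $O(T^{7\varepsilon})$-to-one. ∎

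## 4. From points of $S$ to biased points

**Lemma 6.** *Given $P\in\mathbb N$, $c$ and $\varepsilon$, there is $c'>0$ with the following property. Let $q\le T$ be a modulus, let $A\subset C_q$ be nonempty, and let $\delta=2^{-n}\ge1/(2T)$ with $n\in\mathbb N$. Suppose there are integers $h_1,\dots,h_P,g$ such that:*

(i) *each $h_pA$ lies within distance $\delta$ of a translate of $S$;*

(ii) *$\max_p\|h_py\|>\delta$ for every nonzero $y\in C_q$;*

(iii) *$\gcd(g,q)\le k_0$ and $\mathbb E_j|\hat\mu_A(gb^j)|\ge c$.*

*Then $|A|\ll T^\varepsilon B_{c'}(q)^\theta$.*

*Proof.* We first show that for some $t$ independent of $T$, $q$ and $A$,
$$\|\mu_A^{*t}\|_\infty\ll T^\varepsilon|A|^{-1/\theta}.\tag{5}$$
Apply Theorem B with $\sigma=\varepsilon/((3+1/\theta)P)$ and a large constant $D_0$, obtaining $D$ and $\eta$. Let $m$ be the least multiple of $D$ with $2^m\ge(2T)^P$.

Concatenate the first $n$ binary digits of the points $h_py$, by putting
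$$a_p(y)=\lfloor2^n\{h_py\}\rfloor,\qquad\Phi(y)=\sum_{p=1}^Pa_p(y)2^{-pn}\in C_{2^m}.$$
By (ii), $\Phi$ is injective. Let $\nu=\mu_{\Phi(A)}$.

We claim that any uniform subset of a translate of $\Phi(A)$ has branching numbers $R_i\le2^{\theta D}$ for all but at most $P$ indices $i$.

Suppose first that $(p-1)n\le iD$ and $(i+1)D\le pn$ for some $p\le P$. On a dyadic interval of length $2^{-iD}$, the values $a_1,\dots,a_{p-1}$ are fixed. By (i), multiplication by $2^{(p-1)n}$ takes the points of $\Phi(A)$ in that interval to within $2\delta$ of a translate of $S$. Fix $\theta'\in(\kappa,\theta)$. By Lemma 3(a), the part of $\Phi(A)$ in any arc of length $2^{-iD}$ is covered by $O(2^{\theta'D})$ arcs of length $2^{-(i+1)D}$. So $R_i\le2^{\theta D}$ if $D_0$ is large enough.

If $iD\ge Pn$, then $R_i=1$. At most $P$ other indices remain, which proves the claim.

The norms $\|\nu^{*u}\|_2$ are non-increasing in $u$ and lie in $[2^{-m/2},1]$. So some $u\le t_0:=\lceil1/\eta\rceil$ satisfies
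$$\|\nu^{*u}*\nu\|_2\ge2^{-\eta m}\|\nu^{*u}\|_2 .$$
Apply Theorem B with $\lambda=\nu^{*u}$, and let $L$ be the number of $i$ with $R_i''>1$. Then
$$2^{-\sigma m}|A|\le|A''|\le2^{PD+\theta DL},\qquad|A'|\ge2^{DL-\sigma m}.$$
Also $\|\lambda|_{A'}\|_2^2\le2/|A'|$. Taking $t=2t_0$, we obtain
$$\|\nu^{*t}\|_\infty\le\|\lambda\|_2^2\le\frac{2^{2\sigma m+1}}{|A'|}\ll2^{(3+1/\theta)\sigma m}|A|^{-1/\theta}\ll T^\varepsilon|A|^{-1/\theta}.$$

If $y_1+\dots+y_t$ is prescribed, then $\sum_i\{h_py_i\}$ has at most $t$ possible values, so $\sum_ia_p(y_i)$ has at most $t^2$. Therefore $\|\mu_A^{*t}\|_\infty\le t^{2P}\|\nu^{*t}\|_\infty$. This proves (5).

Now take independent uniform $Y_1,\dots,Y_{2t}\in A$, and put
$$Z=g(Y_1+\dots+Y_t-Y_{t+1}-\dots-Y_{2t}).$$
By (iii),
$$\mathbb E\,\beta(Z)=\mathbb E_j|\hat\mu_A(gb^j)|^{2t}\ge c^{2t}.$$
With $c'=c^{2t}/2$, the point $Z\in C_q$ is therefore $c'$-biased with probability at least $c'$. Each value of $Z$ has probability at most $k_0\|\mu_A^{*t}\|_\infty$. By (5), $c'\ll B_{c'}(q)T^\varepsilon|A|^{-1/\theta}$. ∎

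The next lemma supplies condition (ii) at a very coarse scale.

**Lemma 7.** *Given $\varepsilon$, there are $P$ and $s_0$ such that the following holds for large $T$. Let $q\le T$, let $s\ge s_0$ be prime, and let $\zeta$ be an integer with $\zeta^s\equiv1\pmod q$ and $\gcd(\zeta-1,q)=1$. Then there is a set $E$ of at most $P$ powers of $\zeta$ such that*
$$\max_{h\in E}\|hy\|>T^{-\varepsilon}\quad\text{for every nonzero }y\in C_q.$$

*Proof.* Put $\rho=T^{-\varepsilon/2}$, $k=\lceil8/\varepsilon\rceil$, $\eta=\varepsilon/(8k^2)$, $P=1+\lceil1/\eta\rceil$ and $s_0=k+1$. Write
$$V(E,\rho)=\{y\in C_q:\|hy\|\le\rho\text{ for all }h\in E\}.$$
Start with $E=\{1\}$. Adjoin powers of $\zeta$ one at a time, as long as doing so divides $|V(E,\rho)|$ by at least $T^\eta$. This stops with $|E|\le P$ and
$$|V(E\cup\{\zeta^i\},\rho)|>T^{-\eta}|V(E,\rho)|\quad\text{for all }i.$$
Splitting $[-2\rho,2\rho]^E$ into cubes of side $\rho$ shows that $|V(E,2\rho)|\le4^P|V(E,\rho)|$.

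Let $y\in V(E,T^{-\varepsilon})$. We must show that $y=0$.

For each $i$, the translates $uy+V(E\cup\{\zeta^i\},\rho)$ with $0\le u\le T^{2\eta}$ all lie in $V(E,2\rho)$. For large $T$, two of them must meet. So there is an integer $1\le u_i\le T^{2\eta}$ with $\|u_i\zeta^iy\|\le2\rho$.

Write $y=a/q$. We obtain rationals $w_i$, which we may take to be $s$-periodic in $i$, such that
$$w_i\in\zeta^ia/q+u_i^{-1}\mathbb Z,\qquad|w_i|\le2\rho .$$
Let $W$ be a $k\times k$ submatrix of $(w_{i+j})_{0\le i,j<s}$. Let $u\le T^{\varepsilon/4}$ be the product of the corresponding $k^2$ integers $u_{i+j}$. Then $uW$ is an integer matrix plus $1/q$ times an integer matrix of rank at most one. Hence $q\det(uW)\in\mathbb Z$. On the other hand,
$$|q\det(uW)|\le T\,k!\,(2T^{-\varepsilon/4})^k<1 .$$
So $\det W=0$, and the matrix $(w_{i+j})$ has rank less than $k\le s-1$.

This rank is the number of $s$-th roots of unity at which $\sum_{i<s}w_iX^i$ does not vanish. The polynomial therefore vanishes at a primitive $s$-th root of unity. Since the cyclotomic polynomial is irreducible over $\mathbb Q$, all the $w_i$ are equal.

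From $w_0=w_1$ we get $u_0u_1(\zeta-1)y=0$, and hence $u_0u_1y=0$. But $\|y\|\le T^{-\varepsilon}<1/(u_0u_1)$, so $y=0$. ∎

We can now prove the main counting estimate.

**Proposition 8.** *Given $\varepsilon$, there is $s_0$ with the following property. Let $1\le Q\le T$, and let $\mathcal Q$ be a set of moduli at most $Q$ that is closed under taking divisors. Let $v$ be a periodic point, and let $Y$ be a set of points with denominators in $\mathcal Q$. Assume one of the following:*

(a) *$v+Y\subset S$.*

(b) *There are $m\ge1$ and a prime $s\ge s_0$ such that every $y\in Y$ satisfies $b^{ms}y=y$ and $\gcd(\operatorname{den}y,b^m-1)=1$, and $v+y+w\in S$ for some $w=w(y)$ with $b^mw=w$.*

*Then*
$$|Y|\ll T^\varepsilon Q^\theta\sum_{q\in\mathcal Q}q^{-\theta}.$$

*Proof.* Let $Y_q=\{y\in Y:\operatorname{den}y=q\}$, and suppose this set is nonempty. We show that
$$|Y_q|\ll T^{2\varepsilon}B_{c'}(q)^\theta\tag{6}$$
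for a constant $c'>0$.

In case (a), apply Lemma 6 to $A=Y_q$, with $P=1$, $h_1=1$, and $\delta$ a power of 2 in $[1/(2T),1/T)$. Conditions (i) and (ii) are clear. Since $b^j(v+A)\subset S$, Lemma 3(b) gives $\sum_{k\le k_0}|\hat\mu_A(kb^j)|\ge c_0$ for every $j$. So (iii) holds for some $1\le g\le k_0$, with $c=c_0/k_0$.

In case (b), put $\zeta=b^m$. Take $s_0\ge2k_0/c_0^2$ large enough for Lemma 7, and let $h_1,\dots,h_P$ list the resulting set $E$, with repetitions if needed. Let $\delta$ be a power of 2 in $(T^{-\varepsilon}/2,T^{-\varepsilon}]$. Then (ii) holds.

Partition $Y_q$ into $1/\delta\le2T^\varepsilon$ classes, according to the dyadic interval of length $\delta$ containing $w(y)$. Let $A$ be a nonempty class. Since
$$h_pv+h_py+w=h_p(v+y+w)\in S,$$
condition (i) holds for $A$.

For (iii), fix $y\in A$ and $j$. The points $b^j\zeta^u(v+y)+b^jw$ lie in $S$ for all $u\ge0$. By Lemma 3(b),
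$$\sum_{k\le k_0}\big|\mathbb E_u\,e(kb^j\zeta^u(v+y))\big|^2\ge c_0^2 .$$
Average over $j$ and $y$, expand the square, and shift $u$ and $j$. This gives
$$c_0^2\le\sum_{k\le k_0}\mathbb E_u\mathbb E_j\mathbb E_{y\in A}\,e\big(kb^j(\zeta^u-1)(v+y)\big)\le\sum_{k\le k_0}\mathbb E_u\mathbb E_j\big|\hat\mu_A(k(\zeta^u-1)b^j)\big| .$$
The terms with $s\mid u$ contribute at most $k_0/s\le c_0^2/2$. If $s\nmid u$, then $\gcd(\zeta^u-1,q)=1$. So (iii) holds for some $g=k(\zeta^u-1)$, with $c=c_0^2/(2k_0)$. Applying Lemma 6 to each class proves (6).

Finally, Proposition 5 gives
$$|Y|\ll T^{3\varepsilon}\sum_{q\in\mathcal Q}(Q/q^\flat)^\theta\ll T^{4\varepsilon}Q^\theta\sum_{q\in\mathcal Q}q^{-\theta},$$
because $q\mapsto q^\flat$ maps $\mathcal Q$ into itself and is $O(T^\varepsilon)$-to-one. ∎

## 5. Steps with a small drop in energy

For periodic $x$ and $m\ge1$ define
$$F_m^x(k,j)=\mathbb E_u\,e(kb^{j+um}x),\qquad\mathcal E_m(x)=\sum_{k=1}^{k_0}\mathbb E_j|F_m^x(k,j)|^2\in[0,k_0].$$
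The sequence $F_m^x(k,\cdot)$ is the orthogonal projection of $j\mapsto e(kb^jx)$ onto the $m$-periodic sequences. Hence, for $m'\mid m$,
$$\mathcal E_m(x)-\mathcal E_{m'}(x)=\sum_{k\le k_0}\mathbb E_j|F_m^x(k,j)-F_{m'}^x(k,j)|^2\ge0.\tag{7}$$

**Lemma 9.** *There is $\eta_0>0$, depending only on $b$ and $S$, with the following property. Let $m'\mid m$, let $v$ be periodic, and let $Q\ge1$. Let $Y$ be the set of points $y$ such that:*

- *$\operatorname{den}y\le Q$, $b^my=y$ and $\gcd(\operatorname{den}y,b^{m'}-1)=1$;*
- *for some $w$ with $b^{m'}w=w$, the point $x=v+y+w$ lies in $S$ and satisfies $\mathcal E_m(x)-\mathcal E_{m'}(x)\le\eta_0$.*

*Then $|Y|\ll Q^{1/2}$.*

*Proof.* Assume $Y\neq\emptyset$, and write $G=F_m^v$. For $x=v+y+w$ as in the statement,
$$F_m^x(k,j)=G(k,j)\,e(kb^j(y+w)).$$
By Lemma 3(b), for each $j$ there is $k_j\le k_0$ with $|G(k_j,j+m')|\ge c_0$. Take the least such $k_j$. It does not depend on $y$.

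Put $z=(b^{m'}-1)y$. Then
$$|G(k,j+m')e(kb^jz)-G(k,j)|=|F_m^x(k,j+m')-F_m^x(k,j)| .$$
Since $F_{m'}^x$ is $m'$-periodic in $j$, (7) shows that the mean square of the right side, summed over $k$, is at most $4\eta_0$.

Fix $y'\in Y$, with corresponding $z'$. By the triangle inequality,
$$\mathbb E_j|e(k_jb^j(z-z'))-1|^2\le16\eta_0/c_0^2 .$$
Since $|e(\alpha)-1|\ge4\|\alpha\|$, the periodic point $\xi=k_0!\,(z-z')$ satisfies
$$\operatorname{den}\xi\le Q^2,\qquad\mathbb E_j\|b^j\xi\|^2\le\eta_1:=(k_0!)^2\eta_0/c_0^2.\tag{8}$$
By the coprimality assumption, $y\mapsto\xi$ is at most $k_0!$-to-one. So it suffices to count the periodic points satisfying (8).

Let $n$ be least with $b^n>Q^4$. The points satisfying (8) form a union of orbits. By Markov's inequality, at least half of them satisfy $\sum_{j<n}\|b^j\xi\|^2\le2\eta_1n$.

For such a point, let $\xi_j\in[-\frac12,\frac12)$ represent $b^j\xi$, and put $a_j=b\xi_j-\xi_{j+1}$. The $a_j$ are integers with $|a_j|\le b$, and $a_j=0$ when $|\xi_j|<1/(2b)$. So at most $8b^2\eta_1n$ of $a_0,\dots,a_{n-1}$ are nonzero. If $\eta_0$ is small enough, there are at most $b^{n/8}\ll Q^{1/2}$ such words.

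Two points with the same word differ by at most $b^{-n}<Q^{-4}$. Their denominators are at most $Q^2$, so they are equal. ∎

## 6. Primes of given order

Fix $\varepsilon$, and let $s_0$ be as in Proposition 8. Let $\omega^*(m)$ be the number of distinct primes $s\ge s_0$ dividing $m$.

Call a prime $r\mid b^m-1$ *$m$-tame* if $\omega^*(\operatorname{ord}(r))\ge\varepsilon\,\omega^*(m)$, and *$m$-wild* otherwise. Let $\mathcal Q_m$ be the set of divisors $q$ of $b^m-1$ whose largest divisor composed of $m$-wild primes is at most $T^\varepsilon$. This set is closed under taking divisors.

**Lemma 10.** *Uniformly in $m$, we have $\sum_{q\in\mathcal Q_m}q^{-\theta}\ll T^\varepsilon$.*

*Proof.* There are at most $d\log_2b$ primes of order $d$, and each is $1\bmod d$. Therefore
$$\sum_{\operatorname{ord}(r)=d}r^{-\theta}\le\sum_{1\le i\le d\log_2b}(id)^{-\theta}\ll d^{-2\sigma},\qquad\sigma:=\theta-\tfrac12>0.\tag{9}$$
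Put $n=\omega^*(m)$. The order of an $m$-tame prime divides $m$ and is at least $\lceil\varepsilon n\rceil!$. Thus
$$\sum_{r\ m\text{-tame}}r^{-\theta}\ll(\lceil\varepsilon n\rceil!)^{-\sigma}\sum_{d\mid m}d^{-\sigma}\le(\lceil\varepsilon n\rceil!)^{-\sigma}(1-2^{-\sigma})^{-n-s_0}\ll1 .$$
So the Euler product over the tame primes is bounded. The wild part of $q$ takes at most $T^\varepsilon$ values. ∎

## 7. Proof of Theorem 1

We may assume that $T$ is a power of 2. Put $M=2\lceil k_0/\eta_0\rceil+2$, and note that $M$ does not depend on $\varepsilon$.

We first count the periodic points $x\in S$ with $\operatorname{den}x\le T$. By Lemma 3(c), the period $\ell$ of $x$ is $O(T^\varepsilon)$.

**Decomposition by primes.** For $r\mid b^\ell-1$, let $r^{a_r}$ and $r^{u_r}$ be the exact powers of $r$ dividing $b^\ell-1$ and $b^{\operatorname{ord}(r)}-1$ respectively. By the lifting-the-exponent lemma, $\prod_rr^{a_r-u_r}$ divides $(b+1)\ell$.

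For each $\ell$ and $r$, fix coset representatives for $C_{r^{u_r}}$ in $C_{r^{a_r}}$, including $0$. Since $C_{b^\ell-1}=\bigoplus_rC_{r^{a_r}}$, we can write
$$x=x^0+\sum_rx_r,\qquad x_r\in C_{r^{u_r}},$$
where $x^0$ is a sum of representatives. Given $\ell$, there are at most $(b+1)\ell$ possibilities for $x^0$.

The $r$-component of $x$ either equals $x_r$ or has denominator greater than $r^{u_r}$. Hence
$$\prod_r\operatorname{den}x_r\le T.\tag{10}$$

For $m'\mid m\mid\ell$ put
$$w(m)=\sum_{\operatorname{ord}(r)\mid m}x_r,\qquad y(m,m')=w(m)-w(m').$$
Both points are fixed by $b^m$, and the denominator of $y(m,m')$ is coprime to $b^{m'}-1$.

**A chain of divisors.** Suppose $m\mid\ell$ and $\omega^*(m)\ge1$. Choose uniformly at random a prime $s\ge s_0$ dividing $m$. If $x_r$ occurs in $y(m,m/s)$, then $s\mid\operatorname{ord}(r)$. For an $m$-wild prime $r$, this has probability less than $\varepsilon$.

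By (10), the expected logarithm of the wild part of $\operatorname{den}y(m,m/s)$ is therefore at most $\varepsilon\log T$. So some prime $s\ge s_0$ dividing $m$ satisfies
$$\operatorname{den}y(m,m/s)\in\mathcal Q_m .$$

Start from $m=\ell$, and repeatedly pass from $m$ to such an $m/s$, until $\omega^*(m)=0$. At that point there are no $m$-wild primes, so $\operatorname{den}w(m)\in\mathcal Q_m$.

By (7), $\mathcal E_m(x)$ is non-increasing along this chain. Call a step a *jump* if it changes $\lfloor\mathcal E_m(x)/\eta_0\rfloor$. There are at most $k_0/\eta_0$ jumps. Merge each maximal run of the other steps into a single *slow* step. Along a slow step, $\mathcal E_m(x)$ drops by at most $\eta_0$.

We obtain a chain $\ell=m_0,m_1,\dots,m_n$ with $n\le M-1$, and a decomposition
$$x=x^0+y_1+\dots+y_{n+1},$$
where $y_i=y(m_{i-1},m_i)$ for $i\le n$ and $y_{n+1}=w(m_n)$. Let $Q_i\le T$ be the least power of 2 with $\operatorname{den}y_i\le Q_i$. By (10), $\prod_iQ_i\le2^MT$.

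**Counting.** Record $\ell$, $x^0$, $n$, the $m_i$, the $Q_i$, and which steps are jumps. There are $O(T^{(M+2)\varepsilon})$ possible records.

Fix a record and fix $y_1,\dots,y_{i-1}$. Put $v=x^0+y_1+\dots+y_{i-1}$. For $i\le n$ we have $x=v+y_i+w(m_i)$, and for $i=n+1$ we have $x=v+y_i$. We bound the number of possibilities for $y_i$.

- If step $i$ is slow, Lemma 9 gives $O(Q_i^{1/2})$.
- If step $i$ is a jump, apply Proposition 8(b) with $m=m_i$, $s=m_{i-1}/m_i$ and $\mathcal Q=\mathcal Q_{m_{i-1}}\cap[1,Q_i]$. With Lemma 10, this gives $O(T^{2\varepsilon}Q_i^\theta)$.
- If $i=n+1$, apply Proposition 8(a) with $\mathcal Q=\mathcal Q_{m_n}\cap[1,Q_i]$. With Lemma 10, this gives $O(T^{2\varepsilon}Q_i^\theta)$.

Multiply these bounds and sum over the records. The number of periodic points of $S$ with denominator at most $T$ is $O(T^{\theta+(3M+2)\varepsilon})$. Since $M$ does not depend on $\varepsilon$, it is $O(T^{\theta+\varepsilon})$ for every $\varepsilon>0$.

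**General denominators.** Let $x\in S$ be rational with $\operatorname{den}x\le T$. Write $x=x'+x''$, where $q'=\operatorname{den}x'$ divides a power of $b$ and $x''$ is periodic. Then $\operatorname{den}x''\le T/q'$. Also $x''\in S$, because $x''=b^jx$ for a suitable $j$.

Given $q'$ and $x''$, the set $S\cap(x''+C_{q'})$ has $O(q'^\theta)$ points by Lemma 3(a). Therefore
$$N_S(T)\ll\sum_{q'}q'^{\,\theta}(T/q')^{\theta+\varepsilon}\ll T^{\theta+\varepsilon},$$
where $q'$ runs over the divisors of powers of $b$. Since $\theta$ can be taken arbitrarily close to $\max(\kappa,1/2)$, Theorem 1 follows. ∎

## 8. Proof of Theorem 2

**Counting.** The image of $K$ in $\mathbb T$ is closed, proper and $\times b$-invariant, and $\kappa\ge1/2$. So Theorem 1 gives $N_K(T)\ll T^{\kappa+\varepsilon}$.

Fix $a\in\mathcal D$. Let $R_n\subset K$ be the set of $|\mathcal D|^n$ points whose first $n$ digits lie in $\mathcal D$ and whose later digits all equal $a$. Their denominators are less than $b^{n+1}$. This gives the lower bound in part 1.

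**Upper bounds for dimension.** By part 1, the sum $\sum_{p/q\in K}q^{-\alpha}$ over reduced fractions converges for $\alpha>\kappa$. The natural covering gives
$$\dim_HW_K(q\mapsto q^{-\tau})\le\kappa/\tau\qquad(\tau>0).$$
This proves the upper bounds in parts 2 and 3. It also shows that $\{\tau_K>\tau\}$ is a countable union of sets of dimension less than $\kappa/\tau$. Hence
$$\mathcal H^{\kappa/\tau}(\{\tau_K>\tau\})=0.\tag{11}$$

Every point of $K$ is within $b^{-n}$ of $R_n$, so $\tau_K\ge1$ at every irrational point of $K$. By (11), $\tau_K=1$ almost everywhere.

**Lower bounds for dimension.** These are standard; compare [LSV]. The set $K$ is Ahlfors $\kappa$-regular, so the mass transference principle [BV, Theorem 3] applies in the following form. Suppose that balls $B(x_i,\rho_i)$ centred on $K$, with $\rho_i\to0$, cover each point of $K$ infinitely often. Then for $\tau\ge1$,
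$$\mathcal H^{\kappa/\tau}\big(K\cap\limsup_iB(x_i,\rho_i^\tau)\big)>0 .$$

Apply this to the balls of radius $b^{-n}$ centred on $R_n$, for all $n$. We get $\mathcal H^{\kappa/\tau}(\{\tau_K\ge\tau\})>0$. With (11), this completes part 3.

For part 2, let $\tau>\max(1,\delta_\psi)$. Since $\psi$ is non-increasing, $\psi(b^{n+1})\ge b^{-n\tau}$ for infinitely many $n$. Apply the principle using only these $n$. Every irrational point of the resulting limsup set lies in $W_K(\psi)$, so $\dim_HW_K(\psi)\ge\kappa/\tau$. Let $\tau$ decrease to $\max(1,\delta_\psi)$. ∎

## 9. Remarks

**Overlapping systems.** Let $K$ be the attractor of maps $x\mapsto(x+p_i)/b$ with arbitrary integers $p_i$, and suppose $K$ has empty interior. Theorem 1 applies to $K\bmod1$. Combined with the lower bound in [Da], it makes the dimension formula of [Da, Theorem 1.5] unconditional whenever $\dim_HK\ge1/2$.

**Short periods alone do not suffice.** Conjecture 1.4 of [Da] asserts that only $x^{o(1)}$ moduli $q\le x$ satisfy $\operatorname{ord}(q)\le q^{f(q)}$, whenever $f$ decreases to 0. A classical construction of Erdős shows that this fails.

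By [Er], there is $\alpha\in(0,1)$ such that $\gg y/\log y$ primes $r\le y$ have no prime factor of $r-1$ above $y^{1-\alpha}$. Put $m=\lfloor y^{1-\alpha/2}\rfloor$ and $x=y^m$. Products of $m$ distinct such primes not dividing $b$ give at least $x^{\alpha/2-o(1)}$ moduli $q\le x$. For large $y$, each of them satisfies
$$\operatorname{ord}(q)\le y^{\pi(y^{1-\alpha})}=\exp(O(y^{1-\alpha}))\le q^{1/\log\log q}.$$
Moduli of this kind are the reason for the chain argument in §§5–7.
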